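\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={6.5in,9.2in},centering,letterpaper]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}{Hypothesis}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ff}{\mathfrak f}
\newcommand{\ee}{\mathfrak e}

\title{Global Decay in Generalized KdV Equations:\\ Quadratic Nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study generalized Korteweg--de Vries equations on $\mathbb R$ whose nonlinearity consists of a quadratic term, a defocusing or vanishing cubic term, and an arbitrary smooth remainder of order five. These equations are in general not integrable, and their quadratic term is not perturbative, however small the data. We prove that small localized solutions whose mean has the sign opposite to that of the solitons decay for all time, at the rate $t^{-1/3+\sigma}$ for any fixed $\sigma>0$. Near the wave front, and everywhere after averaging in time, the decay is strictly faster than that of the linear flow. The proof does not use inverse scattering. It combines an almost monotone functional of pseudoconformal type for the Miura variable with an interaction Morawetz estimate, and with a transport estimate which prevents the formation of bound states.
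\end{abstract}

\section{Introduction}

We study the generalized Korteweg--de Vries equation on the line,
\begin{equation}\label{eq}
u_t+u_{xxx}-6uu_x-6\beta^2u^2u_x+f(u)_x=0,\qquad u(0,\cdot)=u_0 .
\end{equation}
Here $u$ is real, $\beta\ge0$, and $f$ is a smooth function with $f(u)=O(u^5)$ as $u\to0$. No sign or size condition is imposed on $f$. Up to a change of frame and multiplication of $u$ by a constant, (\ref{eq}) includes every equation $u_t+(u_{xx}+F(u))_x=0$ with $F$ smooth, $F''(0)\neq0$, $F'''(0)\le0$ and $F''''(0)=0$. The simplest example is $F(u)=u^2+u^5$. We ask whether small localized solutions disperse.

When $F$ vanishes to third or higher order, the answer is well understood. Decay was obtained for successively lower powers by Strauss \cite{St}, Ponce and Vega \cite{PV}, Christ and Weinstein \cite{CW}, and Hayashi and Naumkin \cite{HN1}. The critical cubic case is treated in \cite{HN2,HG,GPR}. A quadratic term is supercritical: for data of size $\e$ and nonzero mean, it becomes as strong as the dispersion at time $\e^{-3}$. Ifrim, Koch and Tataru \cite{IKT} proved that solutions of KdV obey the linear bounds for $t\ll\e^{-3}$, and explained why this time scale is optimal. Beyond it a soliton or a dispersive shock emerges, so that the global problem is one of large data.

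For KdV itself, the later stage is described by inverse scattering \cite{AS,DVZ}. A perturbation theory based on inverse scattering was developed by Deift and Zhou \cite{DZ} for the defocusing Schr\"odinger equation, and extended to modified KdV by Chen, Liu and Tian \cite{CLT}. It needs a reflection coefficient whose modulus stays away from one, and this fails at zero frequency for generic KdV data. For non-integrable equations with $F''(0)\ne0$, Mu\~noz and Ponce \cite{MP} showed that small solutions which remain bounded in $L^1\cap H^1$ tend to zero on a region of size about $t^{1/2}$. We know of no previous global decay rate, for an open set of localized data, in such an equation. We prove one for (\ref{eq}).

\subsection{Main Results}

To a solution $u$ we associate its Gardner transform $q$, and the zero-energy Jost solution $\psi$ of the Schr\"odinger operator with potential $q$:
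\begin{equation}\label{qpsi}
q=u+\beta u_x+\beta^2u^2,\qquad \psi_{xx}=q\psi,\qquad \psi\to1\ \text{ as }x\to+\infty .
\end{equation}
We write $q_0,\psi_0$ for their initial values, and $x_-=\max(-x,0)$.

\begin{hypothesis}\label{hyp}
The datum $u_0$ is a real Schwartz function, and
\[
\|u_0\|_{H^{N+1}}\le A\e,\qquad \int(1+\e|x|)^2|q_0|\,dx\le A\e,\qquad \psi_0(x)\ge A^{-1}(1+\e x_-).
\]
\end{hypothesis}

The last condition is a quantitative way of saying that $-\p_x^2+q_0$ has neither a bound state nor a resonance at zero.

\begin{theorem}\label{main}
Fix $\beta\ge0$, a smooth $f=O(u^5)$, and numbers $A\ge1$, $\sigma>0$. There are $N=N(\sigma)$, $\e_0>0$ and $C$ with the following property. If Hypothesis \ref{hyp} holds with $0<\e\le\e_0$, then the solution of (\ref{eq}) is global, $\|u(t)\|_{H^N}\le C\e$, and $-\p_x^2+q(t)$ has no negative eigenvalue for any $t\ge0$. For all $t\ge1$ and $x\in\mathbb R$,
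\begin{gather}
|u(t,x)|\le C\big(t^{-2/5}+t^{-1/2}|x|^{1/6}\big),\label{m1}\\
\|u(t)\|_{L^\infty}\le Ct^{-1/3+\sigma},\qquad \|u(t)\|_{L^4}\le Ct^{-1/4+\sigma},\label{m2}\\
\frac1t\int_t^{2t}\|u(t')\|_{L^\infty}\,dt'\le Ct^{-1/3-c_0},\qquad c_0=\tfrac1{2000}.\label{m3}
\end{gather}
\end{theorem}

\begin{corollary}\label{cor}
Let $U$ be a real Schwartz function. The conclusions of Theorem \ref{main} hold for all small $\e>0$ in each of the following cases:
\begin{itemize}
\item[(i)] $u_0=\e U$, where $\int U>0$;
\item[(ii)] $u_0=\e^2U(\e x)$, where $-\p_x^2+U$ has no negative eigenvalue and no bounded zero-energy solution. This includes every $U\ge0$, $U\not\equiv0$.
\end{itemize}
\end{corollary}

The sign in (i) cannot be reversed; see Section \ref{disc}. A solution of the linear equation with nonzero mean has size $t^{-1/3}$ in the region $|x|\lesssim t^{1/3}$ at all large times. Thus (\ref{m1}) and (\ref{m3}) are false for the linear flow: the quadratic term removes the Airy front.

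\begin{remark}[Notation]
We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb R)$. Implicit constants may depend on $\beta,f,A,\sigma$, but not on $\e$ or $t$. From now on we use $1+3t$ as the time variable and call it $t$ again. The data are then given at $t=1$, and $u_t$ in (\ref{eq}) becomes $3u_t$. The operator
\[
L=x-t\p_x^2
\]
commutes with $3\p_t+\p_x^3$.
\end{remark}

\subsection{Outline of Proof}

As long as $\psi>0$, the logarithmic derivative $v=\psi_x/\psi$ solves the defocusing modified KdV equation with a nonlocal forcing term $G$. However, $v\sim1/x$ at $-\infty$. Hence $v$ is not small in any scale-invariant sense, and the small-data theory of \cite{HN2,HG,GPR} does not apply to it.

\subsubsection*{The Monotone Functional}

We replace smallness by monotonicity. The first three conservation laws of modified KdV combine into a functional $Q$ of size
\[
\|Lv-\chi\|_2^2+t^2\int(v^2v_x^2+v^6),
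\]
where $\chi$ is a cutoff which accounts for the tail of $v$. It is an analogue of the pseudoconformal energy of Ginibre and Velo \cite{GV}. Up to lower-order terms and the forcing, it satisfies $(Q/t)'\le\frac13\int v^6$. We show in Section \ref{fixed} that the bound $Q\lesssim t$ implies (\ref{m1}).

\subsubsection*{Absence of Bound States}

The forcing is amplified by the zero-energy Green's function of $-\p_x^2+q$, which would blow up if a bound state were to form. In Section \ref{force} we bound this function by a transport estimate. We then gain a factor $t^{-1/2}$ in $G$ from an exact identity relating $v$, $q_x$ and $Lv$.

\subsubsection*{Absence of Concentration}

At this point both $\int v^6$ and $\|G\|_1$ are bounded by roughly $t^{-1}$, which just fails to be integrable. These bounds are attained only when $v$ concentrates. An interaction Morawetz estimate shows in Section \ref{mor} that this happens for a small fraction of times. The argument is closed in Section \ref{close}.

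\section{The Transformed Equations}

Conservation of mass and energy gives $\|u(t)\|_{H^1}\lesssim\e$. By Kato \cite{K}, a solution of (\ref{eq}) with Schwartz data that are small in $H^1$ is global and is a smooth function of time with values in the Schwartz class.

\subsection{The Gardner Variable}

Put $\varrho=|u|+|q|$. We call a positive weight $\varpi$ \emph{tempered} if $\varpi(x)\lesssim(1+|x-x'|)^{10}\varpi(x')$.

\begin{lemma}\label{gardner}
The function $q$ satisfies
\begin{equation}\label{qeq}
3q_t+q_{xxx}-6qq_x+\ff_x=0,\qquad |\ff|\lesssim\varrho^5 .
\end{equation}
For tempered $\varpi$ and $1\le p\le\infty$,
\begin{equation}\label{transfer}
\|\varpi\varrho\|_p\lesssim\|\varpi q\|_p .
\end{equation}
Moreover,
\begin{equation}\label{exact}
t\,q_x\ff=\p_x\mathcal F+\mathcal R,\qquad |\mathcal F|\lesssim(t\varrho+|x|)\varrho^5,\qquad |\mathcal R|\lesssim(1+\beta|Lu|)\varrho^5 .
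\end{equation}
\end{lemma}

\begin{proof}
Gardner's identity \cite{MGK} reads
\[
3q_t+q_{xxx}-6qq_x=(1+\beta\p_x+2\beta^2u)(3u_t+u_{xxx}-6uu_x-6\beta^2u^2u_x).
\]
Let $F_1'(u)=uf'(u)$, $\tilde f=f+2\beta^2F_1$ and $F_2'(u)=(1+2\beta^2u)\tilde f(u)$, with $F_1(0)=F_2(0)=0$. Then (\ref{qeq}) holds with $\ff=\tilde f(u)+\beta f(u)_x$, because $\beta|u_x|\lesssim\varrho$.

If $\beta=0$, then (\ref{transfer}) is trivial. If $\beta>0$, we solve $\beta u_x+(1+\beta^2u)u=q$ as a linear equation and find $|u|\lesssim e^{-|\cdot|/(2\beta)}*|q|$, which gives (\ref{transfer}).

Finally, $q_x\ff=\p_x(F_2+\beta u_x\tilde f)+\beta^2u_{xx}f(u)_x$. Substituting $tu_{xx}=xu-Lu$ gives (\ref{exact}) with
\[
\mathcal F=t(F_2+\beta u_x\tilde f)+\beta^2xF_1,\qquad \mathcal R=-\beta^2\big(F_1+f(u)_x\,Lu\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{sob}
If $\|q\|_{H^N}\lesssim\e$ on $[1,t]$, then
\[
\|q(t)\|_{H^N}\le(1+C\e)\|q(1)\|_{H^N}\exp\Big(C\int_1^t\|q\|_{W^{1,\infty}}^4\,dt'\Big).
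\]
\end{lemma}

\begin{proof}
For each $j\ge0$, KdV conserves a functional $E_j=\int(\p_x^jq)^2+P_j$, where $P_j$ is a polynomial in $q,\dots,\p_x^{j-1}q$ with terms of degree at least three \cite{MGK}. Thus $E=\sum_{j\le N}E_j=(1+O(\e))\|q\|_{H^N}^2$. The standard product and commutator estimates give, for $j\le N$,
\[
\|\ff\|_{H^N}+\|\p_x^{j+1}\ff-f'(u)\p_x^{j+1}q\|_2\lesssim\|q\|_{W^{1,\infty}}^4\|q\|_{H^N}.
\]
For $\beta>0$ we have used here that $\ff-f'(u)q$ is a smooth function of $u$ of order five, and that $\|u\|_{H^{N+1}}\lesssim\|q\|_{H^N}$. Only $\ff$ contributes to $E'$. After one integration by parts in the terms of highest order, we get $|E'|\lesssim\|q\|_{W^{1,\infty}}^4E$.
\end{proof}

\subsection{The Miura Variable}

Up to rapidly decaying terms, $\psi=1$ near $+\infty$ and $\psi=-W(t)x+W_0(t)$ near $-\infty$, with $W,W_0$ smooth. We call the time $t$ \emph{regular} if $\psi(t,\cdot)>0$ and $W(t)>0$. Regular times form an open set, and at a regular time $-\p_x^2+q\ge0$. At such times we define
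\begin{gather*}
v=\frac{\psi_x}{\psi},\qquad \omega=\psi^2,\qquad s=\int_{-\infty}^x\frac{dz}{\omega},\qquad g=\omega s,\\
G=3v_t+v_{xxx}-6v^2v_x,\qquad \Lambda=Lv+2tv^3 .
\end{gather*}
Then $q=v_x+v^2$. The function $v$ decays rapidly at $+\infty$, and at $-\infty$ it equals $(x-W_0/W)^{-1}$ up to a rapidly decaying term. In particular $G=O(x^{-2})$. The function $g$ is the diagonal Green's function at zero energy; its counterpart at negative energy is the main tool of Killip and Vi\c san \cite{KV}. The quantity $\Lambda$ is the nonlinear vector field used in \cite{HN2,HG}.

\begin{lemma}\label{miura}
At regular times,
\begin{gather}
G_x+2vG=-\ff_x,\qquad G=-\ff-\frac1\omega\int_x^\infty\omega_z\ff\,dz,\label{G}\\
(x+2tq)\,v=\Lambda+tq_x,\label{P34}\\
3s_t=2qs_x+\Gamma_1s,\qquad 3g_t=\p_x\big(-g_{xx}+6v^2g+6v\big)+\Gamma_2\,g,\label{trans}
\end{gather}
where $|\Gamma_1|,|\Gamma_2|\le4\|G\|_1$. The densities $h_0=v^2$ and $h_1=v_x^2+v^4$ satisfy
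\begin{equation}\label{laws}
\begin{aligned}
(3\p_t+\p_x^3)h_0&=3\p_xh_1+2vG,\\
(3\p_t+\p_x^3)h_1&=3\p_xj_1+2v_xG_x+4v^3G,\qquad j_1=v_{xx}^2+8v^2v_x^2+\tfrac43v^6 .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Miura's identity \cite{M} is $3q_t+q_{xxx}-6qq_x=(\p_x+2v)G$. Integrating it from $+\infty$ gives (\ref{G}). The relation $v_{xx}-2v^3=q_x-2qv$ gives (\ref{P34}). With $\Pi=-\int_x^\infty G$, the same relation gives $3(\log\psi)_t=2qv-q_x+\Pi$. Hence
\[
3\omega_t=2q\omega_x-2q_x\omega+2\Pi\omega,\qquad 3(1/\omega)_t=(2q/\omega)_x-2\Pi/\omega .
\]
The equation for $s$ follows by integration, and then $3g_t=2qg_x-2q_xg+\Gamma_2g$. Since $g_x=2vg+1$, we have $-g_{xx}+6v^2g+6v=-2qg+4v^2g+4v$, and the derivative of this expression is $2qg_x-2q_xg$. The laws (\ref{laws}) are checked by differentiation.
\end{proof}

\subsection{The Initial Data}

\begin{lemma}\label{init}
Under Hypothesis \ref{hyp}, the time $t=1$ is regular, and at this time
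\[
|v|\lesssim\frac{\e}{1+\e|x|},\qquad \|xv-1_{x<0}\|_2^2\lesssim\e^{-1},\qquad g\lesssim\e^{-1}+|x| .
\]
Also $\e^2s(1,x)\approx(\e^{-1}+|x|)^{-1}$ for $x\le0$.
\end{lemma}

\begin{proof}
In the variable $y=\e x$, the potential is $\tilde q(y)=\e^{-2}q_0(y/\e)$, and $\int(1+|y|)^2|\tilde q|\le A$. The Volterra equation
\begin{equation}\label{volt}
\psi(y)=1+\int_y^\infty(y'-y)\,\tilde q(y')\psi(y')\,dy'
\end{equation}
gives $\psi\lesssim1+y_-$, as in \cite{DT}. So $\psi\approx1+y_-$, and the bounds on $s$ and $g$ follow. Next, $\psi_y=-\int_y^\infty\tilde q\psi$ is bounded, and is $O((1+y)^{-2})$ for $y>0$. Finally, $y\psi_y-\psi$ is bounded because its derivative $y\tilde q\psi$ is integrable. Hence $xv-1_{x<0}=O((1+\e|x|)^{-1})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}, assuming Theorem \ref{main}]
Only the lower bound on $\psi_0$ needs to be checked. In case (i), as $\e\to0$, $\|\tilde q\|_1$ stays bounded, $\int\tilde q\to\int U$, and $\int(|y|+y^2)|\tilde q|\to0$. By (\ref{volt}), $\psi(y)/(1+y_-\int U)\to1$ uniformly. In case (ii), $\int(1+|y|)^2|\tilde q-U|\to0$, and the Jost solution of $U$ is comparable to $1+y_-$. By (\ref{volt}), the same holds for that of $\tilde q$.
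\end{proof}

\section{Preparation for the Decay Estimates}

\subsection{Parameters and Bootstrap Assumptions}

We fix a small $\delta\in(0,\sigma)$, then an integer $N\ge10/\delta$, and finally take $\e$ small. In exponents of the form $C\delta$, the constant $C$ is absolute. Set
\begin{equation}\label{scales}
t_0=\e^{-2},\quad \tau=\max(t,t_0),\quad X=\tau^{3/5},\quad Y=|x|+X,\quad k=(Y/\tau)^{1/2},\quad w=Y^{1/3}.
\end{equation}
One should think of $k$ as the frequency of the waves near $x$, and of $w$ as the shortest length on which they can concentrate. We will often use that
\[
w^3=\tau k^2,\qquad kw=(Y/X)^{5/6}\ge1 .
\]
All weights built from $Y$ below are tempered. Let $\chi=\chi_0(x/\sqrt t)$, where $\chi_0$ is smooth, equal to $1$ on $(-\infty,-1]$, and equal to $0$ on $[0,\infty)$. Put
\[
\lambda=Lv-\chi,\qquad D(t)=\|\lambda\|_2^2+t^2\int(v^2v_x^2+v^6)\,dx .
\]
Let $T_*$ be maximal such that every $t\in[1,T_*)$ is regular and satisfies
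\begin{equation}\label{boot}
D(t)\le\tau,\qquad \int_1^t\|G\|_1\,dt'\le1,\qquad \|q(t)\|_{H^N}\le2\|q(1)\|_{H^N}.
\end{equation}
Lemma \ref{init} gives $D(1)\lesssim\e^{-1}=t_0^{1/2}$, so $T_*>1$. Our goal is to prove $T_*=\infty$. From here on, $1\le t<T_*$.

\subsection{Elementary Bounds}

We have $\int v^2=\int q=\int q_0\lesssim\e$. At an extremum of $v$ we have $v^2=q$. Using $v_x=q-v^2$ repeatedly, we obtain
\begin{equation}\label{elem}
\|v\|_2^2+\|v\|_\infty^2+\|v_x\|_2+\|v_x\|_\infty\lesssim\e,\qquad \|v\|_{H^N}\lesssim1 .
\end{equation}
Together with (\ref{boot}), this gives
\begin{equation}\label{pot}
\int(v^2v_x^2+v^6)\lesssim\min(\e^3,\tau^{-1}),\qquad \int|v|^3\le\|v\|_2^{3/2}\|v\|_6^{3/2}\lesssim\tau^{-1/4}.
\end{equation}

\begin{lemma}\label{weights}
We have
\begin{equation}\label{xv}
\|xv\|_{L^2(0,\infty)}\lesssim\tau^{1/2},\qquad \int|x|v^4\lesssim1,
\end{equation}
and
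\begin{equation}\label{far}
\|v\|_{H^3(R\le|x|\le2R)}\lesssim R^{-9/20}\qquad\text{for }R\ge\tau^{1+2\delta}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from
\[
\int_0^\infty xv\,Lv=\int_0^\infty(x^2v^2+txv_x^2)-\tfrac t2v(t,0)^2 .
\]
With (\ref{pot}), it implies $\int_0^\infty xv^4\lesssim1$. The second bound then follows from the identity
\begin{equation}\label{xv4}
\int xv^4=\int v^3(\lambda+\chi)-3t\int v^2v_x^2,
\end{equation}
whose right-hand side is $O(1)$.

For (\ref{far}), let $I=\pm[R,2R]$ and $m=\|v\|_{L^2(I)}$. By interpolation, $\|v\|_{H^j(I)}\lesssim m^{1-j/N}$. Since $xv=Lv+tv_{xx}$ and $t\le R^{1-\delta}$, we get $m\lesssim R^{-1/2}+R^{-\delta}m^{1-2/N}$. Hence $m\lesssim R^{-1/2}$, and (\ref{far}) follows.
\end{proof}

\section{Fixed-Time Estimates}\label{fixed}

We measure concentration by
\[
\mu(t)=\tau^{-1/10}+\mu_0(t),\qquad \mu_0(t)=\sup_{|x|\le t^{1+2\delta}}w|v|\quad\text{for }t\ge t_0,\qquad \mu_0(t)=0\quad\text{for }t<t_0 .
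\]

\begin{proposition}\label{static}
We have $\mu\lesssim1$ and
\begin{equation}\label{point}
|v|\lesssim\tau^{-1/5},\qquad |v_x|+v^2\lesssim\mu^{1/3}\frac kw,\qquad \int\frac{v_x^4+v^8}{k^2}\lesssim\frac1\tau .
\end{equation}
If $t\ge t_0$, then also
\begin{equation}\label{Yv4}
|v|\lesssim\frac\mu w,\qquad \int Yv^4\lesssim\log t .
\end{equation}
In this case, a point $x_0$ at which $\mu_0$ is attained lies in an interval $J$ of length at most $w=w(x_0)$ such that
\begin{equation}\label{conc}
\int_Jv^2\cdot\int_J(v^2v_x^2+v^6)\gtrsim\frac{\mu_0^{18}}{wt}.
\end{equation}
\end{proposition}

For $t<t_0$, (\ref{point}) follows from (\ref{elem}), since $\e=\tau^{-1/2}$ and $k^2\ge k/w\ge\tau^{-2/5}$. We therefore assume $t=\tau\ge t_0$, and proceed in three steps.

\subsection*{Step 1: Pointwise Bounds}

As in \cite{IKT}, we regard the bound on $Lv$ as an ordinary differential equation:
\begin{equation}\label{ode}
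v_{xx}=\frac xtv-r,\qquad r=\frac{Lv}t,\qquad \|r\|_{L^2(I)}\lesssim t^{-1/2}\quad\text{if }|I|\le t .
\end{equation}
We claim that
\begin{equation}\label{crude}
|v|+k^{-1}|v_x|\lesssim w^{-1}.
\end{equation}
For $|x|\ge t^{1+2\delta}$, (\ref{far}) gives this with an extra factor $t^{-1/10}$. Fix now $|x_0|\le t^{1+2\delta}$, and evaluate $k,w$ at $x_0$. Note that $t^{-1/2}=kw^{-3/2}$.

(a) Let $|x_0|\le100X$. Then $k\approx1/w$ and $t\approx w^5$. On an interval $I\ni x_0$ of length $w$, H\"older's inequality and (\ref{pot}) give $\|v\|_{L^2(I)}\lesssim w^{-1/2}$. Then (\ref{ode}) gives $\|v_{xx}\|_{L^2(I)}\lesssim w^{-5/2}$, and (\ref{crude}) follows by Sobolev embedding.

(b) Let $x_0>100X$, and $I=[x_0,x_0+1/k]$. By (\ref{xv}) and (\ref{ode}), $k^2\|v\|_{L^2(I)}+\|v_{xx}\|_{L^2(I)}\lesssim t^{-1/2}$. Hence, at $x_0$,
\begin{equation}\label{ell}
|v|+k^{-1}|v_x|\lesssim k^{-3/2}t^{-1/2}=w^{-1}(kw)^{-1/2}.
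\end{equation}

(c) Let $x_0<-100X$. Put $\xi=(|x_0|/t)^{1/2}\approx k$, $\Psi=v-iv_x/\xi$, and $a=|\Psi(x_0)|$. By (\ref{ode}),
\[
|\Psi_x-i\xi\Psi|\le\frac{|x-x_0|}{t\xi}|\Psi|+\frac{|r|}\xi .
\]
Since $w^2/(tk)=k/w\ll1$, it follows that on $J=[x_0-\ell,x_0]$, with $\ell\le w$,
\[
|\Psi(x)-\Psi(x_0)e^{i\xi(x-x_0)}|\lesssim\frac kw\,a+\ell^{1/2}w^{-3/2}.
\]
The left-hand side is at most $a/100$ if $\ell\le ca^2w^3$, with $c$ a small constant. Therefore
\begin{equation}\label{wkb}
\int_Jv^2\gtrsim a^2\ell,\qquad \int_Jv^2v_x^2\gtrsim k^2a^4\ell\qquad\text{whenever}\quad\frac{2\pi}\xi\le\ell\le\min(w,ca^2w^3).
\end{equation}
Note that $\xi w\ge2\pi$. If $ca^2w^2\ge1$, we may take $\ell=w$. Then (\ref{pot}) gives $k^2a^4w\lesssim t^{-1}=k^2w^{-3}$. In either case $a\lesssim1/w$.

This proves (\ref{crude}). Hence $\mu\lesssim1$, and $|v|\lesssim\mu/w\lesssim t^{-1/5}$ for all $x$. Using (\ref{ode}) on an interval of length $\ell=\mu^{2/3}/k$, we find
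\[
|v_x|\lesssim\frac{\mu}{w\ell}+\ell k^2\frac\mu w+\ell^{1/2}t^{-1/2}\lesssim\mu^{1/3}\frac kw .
\]
Since $1/w\le k$, the same bound holds for $v^2$.

\subsection*{Step 2: Concentration}

Let $\mu_0$ be attained at $x_0$, and let $K$ be a large constant. Suppose first that $kw\le K\mu_0^{-2}$. By (\ref{crude}), $|v|\ge\mu_0/(2w)$ on an interval $J$ of length $c\mu_0/k\gtrsim\mu_0^3w$. Thus
\[
\int_Jv^2\gtrsim\frac{\mu_0^5}w,\qquad \int_Jv^6\gtrsim\frac{\mu_0^9}{w^5}=\frac{\mu_0^9}{t(kw)^2}\gtrsim\frac{\mu_0^{13}}t .
\]
Suppose next that $kw>K\mu_0^{-2}$. Since $\mu_0\lesssim1$, case (a) is excluded, and (\ref{ell}) excludes case (b). We may therefore apply (\ref{wkb}), with $a\ge\mu_0/w$ and with $\ell$ a small multiple of $\mu_0^2w$. It gives $\int_Jv^2\gtrsim\mu_0^4/w$ and $\int_Jv^2v_x^2\gtrsim\mu_0^6/t$. This proves (\ref{conc}) in both cases.

\subsection*{Step 3: Integral Bounds}

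We have $|v_x|+v^2\lesssim k^2$ and $|\p_xk^{-2}|\le t^{-1}k^{-4}$. Integrating by parts and using (\ref{ode}), we obtain
\[
\int\frac{v_x^4}{k^2}=-\int v\,\p_x\Big(\frac{v_x^3}{k^2}\Big)\lesssim\int v^2v_x^2+\frac1t\int|vv_x|(|\lambda|+1)\lesssim\frac1t .
\]
Also $v^8/k^2\lesssim v^6$. This completes the proof of (\ref{point}). In view of (\ref{xv}) and $v^2\lesssim t^{-2/5}$, the remaining bound in (\ref{Yv4}) is a consequence of the next lemma.

\begin{lemma}\label{mass}
For $t\ge t_0$, we have $\int_{|x|\le X}v^2\lesssim t^{-1/5}\log t$.
\end{lemma}

The conserved quantity in the proof is a form of the logarithm of the transmission coefficient, which was used to control low frequencies in \cite{KVZ,KT}. We express it through the substitution of Calogero, Degasperis and Fokas \cite{CD,F}.

\begin{proof}
Fix $0<\kappa\le\frac12$, and let $\vartheta$ be the solution of
\begin{equation}\label{theta}
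v=\kappa\sinh\vartheta-\tfrac12\vartheta_x
\end{equation}
which vanishes at $+\infty$. This equation is contracting in the direction of decreasing $x$. So $|\vartheta(x)|\le2\int_x^\infty e^{-2\kappa(z-x)}|v|\,dz$, and $\vartheta$ inherits the smoothness and decay of $v$. Define
\[
\alpha=\kappa\int(\cosh\vartheta-1)\,dx,\qquad B=3\vartheta_t+\vartheta_{xxx}-\tfrac12\vartheta_x^3-6\kappa^2\vartheta_x\sinh^2\vartheta .
\]
Substituting (\ref{theta}) in the definition of $G$ gives $\kappa B\cosh\vartheta-\frac12B_x=G$. Solving for $B$ from $+\infty$ and applying Fubini's theorem, we get $\int\kappa|B|\cosh\vartheta\le\|G\|_1$. Moreover,
\[
(B-3\vartheta_t)\sinh\vartheta=\p_x\big(\vartheta_{xx}\sinh\vartheta-\tfrac12\vartheta_x^2\cosh\vartheta-\tfrac32\kappa^2\sinh^4\vartheta\big).
\]
Hence $3|\alpha'|\le\|G\|_1$, and $\alpha(t)\le\alpha(1)+1$ by (\ref{boot}).

Multiplying (\ref{theta}) by $\tanh(\vartheta/2)$ gives $\alpha=\int v\tanh(\vartheta/2)$. Since $\tanh^2(\vartheta/2)\le\min(1,\cosh\vartheta-1)$,
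\[
\alpha\le\|v\|_{L^1(|x|\le1/\kappa)}+\|v\|_{L^2(|x|\ge1/\kappa)}(\alpha/\kappa)^{1/2}.
\]
Lemma \ref{init} now yields $\alpha(1)\lesssim\log(1/\kappa)$.

For the given time $t$, choose $\kappa=t^{-1/5}$. At this time $|\vartheta|\lesssim1$ and $\|\vartheta\|_2^2\lesssim\kappa^{-1}\log t$. Let $\varphi$ be a smooth cutoff to $|x|\le2X$ which equals one on $|x|\le X$, and put $m=\|\varphi v\|_2+\kappa^{1/2}$. By (\ref{ode}), $\|\varphi v_{xx}\|_2\lesssim\kappa^2m$. An integration by parts then gives $\|(\varphi^2v)_x\|_2\lesssim\kappa m$. We multiply (\ref{theta}) by $\varphi^2v$ and integrate, to get $m^2\lesssim\kappa+\kappa m\|\vartheta\|_2$. Thus $m^2\lesssim\kappa\log t$.
\end{proof}

Proposition \ref{static} is proved. We record its consequences for $q=v_x+v^2$.

\begin{corollary}\label{qcor}
For $1\le t<T_*$,
\begin{gather}
t(|v_x|+v^2+\varrho)\lesssim\frac Y{kw},\qquad \|q\|_\infty\lesssim\mu^{1/3}\tau^{-1/3+\delta},\qquad \|q\|_4^4+\|v_x\|_4^4\lesssim\tau^{-1+2\delta},\label{q1}\\
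\|(k^{-2}+k^4)\varrho^5\|_2\lesssim\mu\,\tau^{-3/2+6\delta},\qquad \|\varrho/k\|_6^6\lesssim\mu^{2/3}\tau^{-1}.\label{q2}
\end{gather}
\end{corollary}

\begin{proof}
By (\ref{transfer}), we may replace $\varrho$ by $|q|$. From (\ref{point}) we have $|q|^3\lesssim\mu k/\tau$, $q^2\lesssim\mu^{2/3}k^4$, and $\|q^2/k\|_2^2\lesssim1/\tau$. The first and last bounds follow at once from (\ref{point}) and these inequalities. For the others, use $k\lesssim\tau^\delta$ on $|x|\le\tau^{1+2\delta}$, and sum (\ref{far}) over dyadic $R$ outside this region. For example, the outer contribution to the first norm in (\ref{q2}) is bounded by $\sum_R(R/\tau)^2R^{-9/4}\lesssim\tau^{-9/4}$.
\end{proof}

\section{Estimates for the Forcing}\label{force}

\begin{proposition}\label{forcing}
For $1\le t<T_*$,
\[
\tau\|G\|_1+\tau^{1/2}\|YG\|_2+\tau^{3/2}\|\ff\|_{H^2}\lesssim\mu^{1/2}\tau^{C\delta}.
\]
\end{proposition}

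The bound on $\ff$ follows from (\ref{q2}), by interpolation with $\|\ff\|_{H^N}\lesssim1$. The bounds on $G$ take two more steps.

By (\ref{q1}), there is a constant $C_1\ge1$ such that $t|q|\le|x|/4$ for $|x|\ge C_1X$. In this region we put $\tilde\omega=\omega/(x+2tq)$. The identity (\ref{P34}) becomes
\begin{equation}\label{tilde}
\omega_x=2\tilde\omega(\Lambda+tq_x),\qquad \frac{\tilde\omega_x}{\tilde\omega}=\frac{2\Lambda-1}{x+2tq}.
\end{equation}

\subsection*{Step 4: The Green's Function}

\begin{lemma}\label{green}
Let $d(x)=\frac14Y^2/(\tau+Y)$. Then $\omega(x')\approx\omega(x)$ whenever $|x'-x|\le d(x)$. Furthermore,
\begin{equation}\label{gs}
g\lesssim\tau+|x|,\qquad \e^2s\gtrsim\frac1{\tau+|x|},\qquad\text{and}\qquad \e^2s\lesssim\frac1{|x|}\quad\text{for }x\le-2\tau .
\end{equation}
\end{lemma}

\begin{proof}
If $|x|\le2C_1X$, then $d\lesssim\tau^{1/5}$, and the first claim follows from $|v|\lesssim\tau^{-1/5}$. Otherwise we use (\ref{tilde}). Since $\|\Lambda-\chi\|_2\lesssim\tau^{1/2}$, the oscillation of $\log|\tilde\omega|$ on $[x-d,x+d]$ is at most $C(\tau^{1/2}d^{1/2}+d)/Y\lesssim1$. On this interval $\omega\approx|x||\tilde\omega|$, and the first claim follows.

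The characteristics of the equation for $s$ in (\ref{trans}) have speed at most one. By (\ref{boot}), it follows that
\begin{equation}\label{char}
s(t,x)\approx s(1,x')\qquad\text{for some }x'\text{ with }|x'-x|\le t .
\end{equation}
As $s$ increases with $x$, Lemma \ref{init} gives both bounds on $s$.

To bound $g$, fix a final time $t$ and a point $x_0$, and freeze the corresponding values of $X$ and $Y$. Let $\varphi=\operatorname{sech}((x-x_0)/X)$. On the time interval $[1,t]$, (\ref{trans}) gives
\[
\Big(\int\varphi g\Big)'\lesssim\Big(X^{-3}+X^{-1}\|v\|_\infty^2+\|G\|_1\Big)\int\varphi g+X^{-1/2}\|v\|_2 .
\]
Since $\|v(t')\|_\infty^2\lesssim t'^{-2/5}$, the time integral of the coefficient is $O(1)$. Also $\e^{-1}\le X$ and $tX^{-1/2}\le X^2$. Gronwall's lemma and Lemma \ref{init} therefore give $\int\varphi g\lesssim XY$ at time $t$.

By the first claim and the monotonicity of $s$, we have $g(x_0)\lesssim g(x)$ for $x_0\le x\le x_0+d$. Hence $g(x_0)\lesssim XY/\min(d,X)\lesssim\tau+Y$.
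\end{proof}

\subsection*{Step 5: The Nonlocal Term}

Let $\Theta=1+|\Lambda|+\beta|Lu|$.

\begin{lemma}\label{Theta}
We have $\|(1+k^2)^{-1}\Theta\|_2\lesssim\tau^{1/2+C\delta}$.
\end{lemma}

\begin{proof}
Let $R\ge\tau$. The functions $1$, $\Lambda$ and $Lv$ have norm $O(R^{1/2})$ in $L^2(-R,R)$. Since $\|Lv\|_{H^{N-2}(-R,R)}\lesssim R$, interpolation bounds the norm of $(Lv)_x$ by $CR^{1/2+\delta}$. By (\ref{xv}) and (\ref{q1}), the same bound holds for
\[
Lq=(Lv)_x-v-xv^2-2tv_x^2+2vLv .
\]
Summation over dyadic $R$ proves the claimed estimate for $1+|\Lambda|+|Lq|$.

It holds for $L(u^2)$ as well. Indeed, $(1+k^2)^{-1}|L(u^2)|\lesssim\tau(u^2+|(u^2)_{xx}|)$, and $\|u^2\|_{H^2}\lesssim\tau^{-1/2+C\delta}$ by (\ref{q1}) and interpolation. If $\beta>0$, then $u=K_\beta*(q-\beta^2u^2)$ with $K_\beta=\beta^{-1}e^{-x/\beta}1_{x>0}$. Hence
\[
Lu=K_\beta*L(q-\beta^2u^2)+(xK_\beta)*(q-\beta^2u^2),
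\]
and the estimate for $Lu$ follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{forcing}]
Let $\varsigma$ be a smooth cutoff at scale $X$, equal to $0$ for $|x|\le C_1X$ and to $1$ for $|x|\ge2C_1X$. By (\ref{tilde}) and (\ref{exact}),
\[
\omega_x\ff=2(1-\varsigma)\omega v\ff+2\varsigma\tilde\omega(\Lambda\ff+\mathcal R)-2(\varsigma\tilde\omega)_x\mathcal F+2\p_x(\varsigma\tilde\omega\mathcal F).
\]
Here $|\mathcal F|\lesssim Y\varrho^5$, $|\varsigma\tilde\omega|\lesssim\omega/Y$, and $|(\varsigma\tilde\omega)_x|\lesssim\omega\Theta/Y^2$. Inserting this in (\ref{G}) gives
\begin{equation}\label{GZ}
|G|\lesssim\varrho^5+Z,\qquad Z=\frac1\omega\int_x^\infty\omega\,\ee\,dz,\qquad \ee=\frac{\Theta\varrho^5}Y+1_{|x|\le2C_1X}\,|v|\varrho^5 .
\end{equation}
Set $\gamma=\tau\int(1+k^2)^2\ee$. Since $k\approx\tau^{-1/5}$ for $|x|\le2C_1X$, Lemma \ref{Theta}, (\ref{q2}) and (\ref{pot}) give
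\[
\gamma\lesssim\Big\|\frac\Theta{1+k^2}\Big\|_2\|(k^{-2}+k^4)\varrho^5\|_2+\|v\|_6\|\varrho/k\|_6^5\lesssim\mu^{1/2}\tau^{-1+C\delta}.
\]
The term $\varrho^5$ in (\ref{GZ}) satisfies the required bounds, because $\|\varrho^5\|_1\lesssim\gamma$ and $Y=\tau k^2$. It remains to prove that $\|Z\|_1\lesssim\gamma$ and $\|YZ\|_2\lesssim\tau^{1/2}\gamma$.

By Fubini's theorem and (\ref{gs}), $\|Z\|_1=\int g\ee\lesssim\gamma$. In the same way, for $R\ge2\tau$,
\[
\int_R^\infty Z\le\int_R^\infty g\ee\lesssim\frac{\tau\gamma}R,\qquad \int_{-\infty}^{-R}Z\le s(t,-R)\int\frac{g\ee}s\lesssim\frac{\tau\gamma}R .
\]
The function $\omega Z$ is nonincreasing. So Lemma \ref{green} gives $Z(x)\lesssim d^{-1}\int_{x-d}^xZ$. Since $Y^2/d=4(\tau+Y)$, a sum over dyadic $R\gtrsim X$ yields
\[
\|YZ\|_2^2\lesssim\sum_R(\tau+R)\Big(\int_{Y\approx R}Z\Big)^2\lesssim\tau\gamma^2 .\qedhere
\]
\end{proof}

\section{Step 6: The Interaction Morawetz Estimate}\label{mor}

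Tao \cite{T} observed that for defocusing KdV equations the energy moves to the left faster than the mass. Dodson \cite{D} turned this into an interaction Morawetz estimate. We use a version in which velocities are measured relative to the rays $x/t=\text{const}$.

\begin{proposition}\label{morawetz}
If $t_0\le T\le T'\le2T$ and $T'<T_*$, then
\[
\int_T^{T'}\mu^{18}\,dt\lesssim T^{1-1/30+C\delta}.
\]
\end{proposition}

\begin{proof}
It suffices to prove this for $\mu_0$.

\emph{Balance laws.} Write $y=x/t$, and define
\[
V=\frac{Lv}t+v^3,\qquad p=vV,\qquad U=2v^2v_x^2+\tfrac13v^6,\qquad e=V^2+U,\qquad P=yh_0+h_1 .
\]
Expanding $vV$ and $V^2$ shows that
\[
P=p+\tfrac12\p_x^2h_0,\qquad y^2h_0+2yh_1+j_1=e+y\p_x^2h_0+\tfrac12\p_x^2(v^4).
\]
The laws (\ref{laws}) therefore take the form
\begin{equation}\label{rel}
\begin{aligned}
\p_th_0+\p_x(yh_0)&=\p_xp+\tfrac16\p_x^3h_0+\tfrac23vG,\\
\p_tP+\p_x(yP)&=\p_xe-\frac Pt+\p_x(y\p_x^2h_0)+\frac{\p_x^2h_0}t+\p_x^3\big(\tfrac12v^4-\tfrac13P\big)+S,
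\end{aligned}
\end{equation}
where $S=\frac23(yvG+v_xG_x+2v^3G)$. By (\ref{G}), (\ref{q1}) and Proposition \ref{forcing},
\begin{equation}\label{S}
\|S\|_1\lesssim t^{-1}\|v\|_2\|YG\|_2+\|v_x\|_2\|\ff_x\|_2\lesssim T^{-3/2+C\delta}.
\end{equation}

\emph{Localization.} Put $k_j=2^jT^{-1/5}$. The region $|x|\le t^{1+2\delta}$ is covered by $O(\log T)$ zones: $|y|\le4k_0^2$, and $k_j^2\le|y|\le4k_j^2$ for $j\ge1$, $k_j\lesssim T^\delta$. Fix one of them. Let $0\le\zeta(y)\le1$ be a cutoff at scale $k_j^2$ which equals one on a fixed relative enlargement of the zone, and for $j\ge1$ vanishes on $|y|\le k_j^2/4$. Denote its support in $x$ by $\Omega$.

In the rest of this proof, $k$ and $w$ stand for the constants $k_j$ and $(Tk_j^2)^{1/3}$. On $\Omega$ they are comparable to the functions in (\ref{scales}), and $T^{1/5}\le w\lesssim T^{1/3+\delta}$. By (\ref{boot}) and (\ref{Yv4}),
\begin{equation}\label{Om}
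\int_\Omega e\lesssim T^{-1+2\delta},\qquad \int_\Omega v^4\lesssim w^{-3}T^\delta .
\end{equation}
Set $\ell_1=wT^{1/30}$ and $\ell_2=wT^{2/15}$. By (\ref{Om}), the integral of $v^2$ over the part of $\Omega$ in any interval of length $O(\ell_2)$ is $O(M)$, where
\[
M=w^{-1}T^{1/15+\delta}.
\]

Let $b\ge0$ be smooth, even, supported in $[-2,2]$ and positive on $[-1,1]$. Define
\[
\Phi(t,x,x')=\zeta\Big(\frac xt\Big)\zeta\Big(\frac{x'}t\Big)\,\phi\Big(\frac{T(x-x')}t\Big),\qquad \phi(z)=\int_{z/\ell_2}^{z/\ell_1}b,
\]
and
\[
I(t)=\iint\Phi\,h_0(x)P(x')\,dx\,dx' .
\]
The kernel $\Phi$ is bounded and supported in $|x-x'|\le4\ell_2$. As $w^3\ge\ell_2$, its spatial derivatives of order $n\ge1$ satisfy
\begin{equation}\label{ker}
|\p^n\Phi|\lesssim\sum_{i=1,2}\ell_i^{-n}\,1_{|x-x'|\le4\ell_i}.
\end{equation}
In particular,
\begin{equation}\label{Ib}
\Big|\int\Phi P(x')\,dx'\Big|\lesssim\|p\|_{L^1(\Omega)}+\ell_1^{-2}M\lesssim T^{-1/2+\delta},\qquad |I|\lesssim MT^{-1/2+\delta}.
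\end{equation}

\emph{The time derivative.} Since $\Phi$ depends only on $x/t$ and $x'/t$, its time derivative cancels the transport terms in (\ref{rel}). We substitute $P=p+\frac12\p_x^2h_0$ and move all derivatives onto $\Phi$. The terms with exactly one derivative are
\[
-\iint\big(\p_x\Phi\;p(x)p(x')+\p_{x'}\Phi\;h_0(x)e(x')\big).
\]
Consider the part of this expression in which the derivative falls on the upper limit in $\phi$. After symmetrization in $x$ and $x'$, it equals
\[
\mathcal M=\frac T{t\ell_1}\iint\zeta\Big(\frac xt\Big)\zeta\Big(\frac{x'}t\Big)b\Big(\frac{T(x-x')}{t\ell_1}\Big)\Big[\tfrac12\big(v(x)V(x')-v(x')V(x)\big)^2+v(x)^2U(x')\Big].
\]
The integrand is nonnegative. The difference $I'-\mathcal M$ consists of the following terms, which we bound using (\ref{Om}), (\ref{ker}) and Young's inequality.

\begin{itemize}
\item[(1)] The remaining terms with one derivative. Their kernels are $O(\ell_2^{-1})$, and $2|p(x)p(x')|\le h_0(x)e(x')+h_0(x')e(x)$. They contribute $O(M\ell_2^{-1}T^{-1+2\delta})$.

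\item[(2)] Terms with three derivatives which pair $h_0$ with $p$ or $v^4$. They are bounded by a constant times
\[
\ell_1^{-2}\big(\|v\|_6^3\|V\|_{L^2(\Omega)}+\|v\|_6^6\big)\lesssim\ell_1^{-2}T^{-1+\delta}.
\]

\item[(3)] Terms which pair $h_0$ with $h_0$. Their kernels have the form $\p^5\Phi$, $y\,\p^3\Phi$ or $t^{-1}\p^2\Phi$. Since $\ell_1^{-2}+\ell_1/T\lesssim k^2$, they are bounded by a constant times $\ell_1^{-2}k^2w^{-3}T^\delta=\ell_1^{-2}T^{-1+\delta}$.

\item[(4)] The term $-I/t$ and the two forcing terms. By (\ref{Yv4}) and Proposition \ref{forcing}, $\|vG\|_{L^1(\Omega)}\lesssim w^{-1}T^{-1+C\delta}$. By (\ref{S}) and (\ref{Ib}), these terms contribute $O(MT^{-3/2+C\delta})$.
\end{itemize}

Integrating in time and using (\ref{Ib}), we obtain
\[
\int_T^{T'}\mathcal M\,dt\lesssim T^{C\delta}\big(M\ell_2^{-1}+\ell_1^{-2}+MT^{-1/2}\big)\lesssim w^{-2}T^{-1/15+C\delta}.
\]
At a time when $\mu_0$ is attained in the chosen zone, (\ref{conc}) gives
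\[
\mathcal M\gtrsim\frac{\mu_0^{18}}{\ell_1wT}=\mu_0^{18}\,w^{-2}\,T^{-1-1/30}.
\]
Summing over the zones completes the proof.
\end{proof}

By H\"older's inequality, the average of $\mu^{1/2}t^{C\delta}$ over a dyadic interval at $T\ge t_0$ is $O(T^{-1/1080+C\delta})$. For $t<t_0$ we have $\mu=t_0^{-1/10}$. Hence, if $\delta$ is small enough,
\begin{equation}\label{int}
\int_1^{T_*}\mu^{1/2}\tau^{-1+C\delta}\,dt\lesssim t_0^{-c_0}.
\end{equation}

\section{Step 7: Monotonicity and Global Decay}\label{close}

Define
\[
Q=\|\lambda\|_2^2+Q_4,\qquad Q_4(t,v)=\int\big(2txv^4+10t^2v^2v_x^2+2t^2v^6\big)\,dx .
\]
By (\ref{xv4}),
\begin{equation}\label{Qform}
Q=\|\lambda+tv^3\|_2^2+t^2\int(4v^2v_x^2+v^6)+2t\int\chi v^3 .
\end{equation}
In view of (\ref{pot}), this gives
\begin{equation}\label{coer}
D\lesssim Q+C\tau^{3/4},\qquad Q(1)\lesssim t_0^{1/2}.
\end{equation}

\begin{proposition}\label{mono}
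For $1\le t<T_*$,
\[
Q'=t\int\big(4v^2v_x^2+\tfrac43v^6\big)+O\big(\tau^{1/2}t^{-3/4}+\mu^{1/2}\tau^{C\delta}\big).
\]
\end{proposition}

\begin{proof}
Consider first a Schwartz solution of $3v_t+v_{xxx}=6v^2v_x$. It conserves the integral of $h_2=v_{xx}^2+10v^2v_x^2+2v^6$ \cite{MGK}. By (\ref{laws}) with $G=0$,
\[
\frac d{dt}\int(x^2h_0+2txh_1+t^2h_2)=2t\int(h_2-j_1)=t\int\big(4v^2v_x^2+\tfrac43v^6\big).
\]
The integral on the left is $\|Lv\|_2^2+Q_4$. Since $L$ commutes with $3\p_t+\p_x^3$, this says that
\begin{equation}\label{alg}
\tfrac43\int Lv\;L(v^3)_x+\p_tQ_4+\tfrac13\,dQ_4\big[6v^2v_x-v_{xxx}\big]=t\int\big(4v^2v_x^2+\tfrac43v^6\big),
\end{equation}
where $dQ_4$ is the differential in $v$. Now (\ref{alg}) is an identity for a single Schwartz function $v$ and a number $t$, and all its terms have degree at least four. By truncation, it remains true for our $v$, which satisfies $\p_x^jv=O(|x|^{-1-j})$.

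For our $v$ we have
\[
3\lambda_t+\lambda_{xxx}=2L(v^3)_x+LG-3\chi_t-\chi_{xxx}.
\]
Combining this with (\ref{alg}) gives
\[
Q'=t\int\big(4v^2v_x^2+\tfrac43v^6\big)+\tfrac43\int(L\chi)_xv^3-\tfrac23\int\lambda(3\chi_t+\chi_{xxx})+\tfrac23\int\lambda\,LG+\tfrac13\,dQ_4[G].
\]
The function $(L\chi)_x$ is bounded, so the second term is $O(\tau^{-1/4})$ by (\ref{pot}). The third term is $O(\tau^{1/2}t^{-3/4})$. For the last two, note that
\[
dQ_4[G]=\int tv^3\,(8x+12tv^2)G+20\int tvv_x\,(tv_xG+tvG_x),
\]
and that, by (\ref{G}),
\[
G_x=-\ff_x-2vG,\qquad G_{xx}=-\ff_{xx}+2v\ff_x+(4v^2-2v_x)G .
\]
Since $t(|v_x|+v^2)\lesssim Y$, both terms are bounded by a constant times $D^{1/2}(\|YG\|_2+t\|\ff\|_{H^2})$. Proposition \ref{forcing} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We improve the three bounds in (\ref{boot}).

For $t\le t_0$, the main term in Proposition \ref{mono} is $O(t_0\e^3)=O(t_0^{-1/2})$. Integration gives $Q\lesssim t_0^{1-c_0}$ on this interval. For $t\ge t_0$, (\ref{Yv4}) gives
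\[
\int v^6\le\sup_x\frac{v^2}Y\int Yv^4\lesssim\mu^2X^{-5/3}\log t=\frac{\mu^2\log t}t .
\]
In $tQ'-Q$ the terms $4t^2\int v^2v_x^2$ cancel, by (\ref{Qform}) and Proposition \ref{mono}. Dropping the square in (\ref{Qform}), we are left with
\[
\Big(\frac Qt\Big)'\le\frac13\int v^6+Ct^{-5/4}+C\mu^{1/2}t^{-1+C\delta}\lesssim\mu^{1/2}t^{-1+C\delta}.
\]
By (\ref{int}) and (\ref{coer}), $D\lesssim t_0^{-c_0}\tau$ on $[1,T_*)$.

Next, Proposition \ref{forcing} and (\ref{int}) give $\int_1^{T_*}\|G\|_1\,dt\lesssim t_0^{-c_0}$. Finally, (\ref{q1}) and interpolation give $\|q\|_{W^{1,\infty}}\lesssim\tau^{-3/10}$. The exponent in Lemma \ref{sob} is therefore $O(t_0^{-1/5})$, and $\|q(t)\|_{H^N}\le\frac32\|q(1)\|_{H^N}$. For small $\e$, all three bounds are thus strictly improved.

Suppose that $T_*<\infty$. Then $\psi(T_*,\cdot)$ is a nonnegative, nontrivial solution of a linear equation of second order, so it is positive. By (\ref{char}), $s(t,0)$ stays bounded as $t\uparrow T_*$. By Fatou's lemma, $\psi(T_*,\cdot)^{-2}$ is integrable at $-\infty$, which forces $W(T_*)>0$. Hence $T_*$ is regular. By continuity, (\ref{boot}) persists beyond $T_*$, which is a contradiction. So $T_*=\infty$, and $-\p_x^2+q(t)\ge0$ for all $t$.

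It remains to collect the estimates. By (\ref{point}),
\[
|q|\lesssim k/w=\tau^{-1/2}Y^{1/6}\lesssim t^{-2/5}+t^{-1/2}|x|^{1/6}.
\]
The $L^\infty$ and $L^4$ bounds for $q$ are contained in (\ref{q1}). By Proposition \ref{morawetz} and H\"older's inequality, the average of $\mu^{1/3}$ over $[T,2T]$ is $O(T^{-1/1620+C\delta})$. With (\ref{q1}), this gives (\ref{m3}) for $q$. The decay bounds pass to $u$ by (\ref{transfer}), and $\|u\|_{H^N}\lesssim\|q\|_{H^N}$. The return to the original time variable changes only the constants.
\end{proof}

\section{Discussion and Outlook}\label{disc}

We have shown that small soliton-free solutions of (\ref{eq}) remain soliton-free and disperse for all time. The proof uses conservation laws and changes of variables from the integrable case. It does not need a description of the dispersive shock.

The sign condition in Corollary \ref{cor}(i) is essential. If $\int U<0$, then for small $\e$ the operator $-\p_x^2+q_0$ has a lowest eigenvalue $E\le-c\e^2$ \cite{Si}. Let $\varphi$ be the normalized ground state. While $E<0$, we have $\|\varphi_x\|_2^2\le\|q\|_\infty$, and (\ref{qeq}) gives $3E'=2\int\varphi\varphi_x\ff=O(\|q\|_\infty^{11/2})$. Suppose that the Sobolev and $L^\infty$ bounds of Theorem \ref{main} held, with $\sigma$ small, $N$ large and $C$ independent of $\e$. Then $\|q\|_\infty\lesssim\min(\e,t^{-3/10})$, so the total variation of $E$ would be $O(\e^{13/6})$. Thus $\|q(t)\|_\infty\ge|E(t)|\gtrsim\e^2$ for all $t$, a contradiction. For such data one expects a single soliton together with radiation obeying our bounds. We have not proved this.

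We do not expect the rates to be sharp; the asymptotics for KdV suggest $t^{-1/2}$ in $L^\infty$. Two classes of nonlinearities also remain open. For a focusing cubic term, the Gardner transform is no longer real. For a quartic term, the bound of Proposition \ref{forcing} loses a power of $t$. The following heuristic suggests that order four is critical. Radiation of amplitude $t^{-1/2}$ exerts through $u^4$ a mean force of size $t^{-2}$ over a length $t$. This should leave behind an effective potential of size $x^{-2}$, which is the borderline case of Hardy's inequality. Excluding bound states would then require estimates with no loss in $t$ at all.

\end{document}
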